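# How to improve on the Anderson–Rubin test, and when this is impossible

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a regression with one endogenous regressor and $k\ge2$ instruments, the Anderson–Rubin test uses $k$ degrees of freedom for a single restriction. Under homoskedasticity it is nevertheless known to be admissible. We decide its admissibility for every covariance structure and every level: the test is admissible if and only if the cross-covariance matrix of the reduced-form and first-stage coefficients is symmetric. Heteroskedasticity preserves this symmetry, whereas serial or cluster dependence can destroy it. Without symmetry, another test of the same size has strictly higher power at every alternative. Generically, this test can also be made efficient under strong instruments, up to a loss that is exponentially small in $k$. Finally, we show that the score test is inadmissible for every covariance structure. An explicit modification removes its known failure at distant alternatives and raises its power everywhere.

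## 1 Introduction

The Anderson–Rubin (AR) test and the score (LM) test are standard tools for inference with possibly weak instruments (Anderson and Rubin, 1949; Kleibergen, 2002; Moreira, 2009). Their robust versions allow for heteroskedastic and dependent errors (Stock and Wright, 2000; Kleibergen, 2005). Both have correct size, but each has a weakness in overidentified models. The AR test is inefficient when the instruments are strong. The LM test can have low power against alternatives that are easy to detect. A basic question is whether these weaknesses are the price of good power elsewhere, that is, whether the tests are admissible.

For homoskedastic errors, Chernozhukov, Hansen and Jansson (2009) proved that the AR test is admissible, and concluded that it does not waste degrees of freedom in any conventional sense. For general covariance matrices, Moreira and Moreira (2019) established optimality of the AR test among unbiased tests when $k=1$. They and Montiel Olea (2020) also related admissibility to the maximization of weighted average power. Andrews (2016) studied a class containing both tests and obtained admissibility conditionally on a sufficient statistic for the nuisance parameter, which does not imply unconditional admissibility. Moreira and Ridder (2020) and Moreira, Ridder and Sharifvaghefi (2026) showed how severely the LM test can fail, and recommend other procedures. To our knowledge, the admissibility of the two tests in the overidentified model with a general covariance matrix has remained open. We settle it for both.

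Our starting point is the remedy of Preinerstorfer (2018) for the zero-power trap in testing for correlation, a finite-sample form of the power enhancement of Fan, Liao and Yao (2015). One lowers the level of an initial test by $\varepsilon$, spends the saving near the direction in which the data concentrate under extreme alternatives, and recalibrates the size. That construction preserves power approximately. To obtain domination, we let the added region, and sometimes $\varepsilon$, depend on the conditioning statistic. We then pay for the added region out of a strict gain obtained elsewhere.

Section 2 sets up the problem. Section 3 characterizes admissibility of the AR test. Section 4.1 shows that the improvement can be large, and Section 4.2 treats the LM test. Section 5 gives some numbers, and Section 6 concludes. The proofs are in Appendices A and B.

## 2 Framework

### 2.1 Model and testing problem

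Consider the reduced form
$$y_1=Z\pi\beta+v_1,\qquad y_2=Z\pi+v_2,$$
where $Z$ is a nonrandom $n\times k$ matrix of rank $k\ge2$, and $(v_1,v_2)$ is a nondegenerate centered Gaussian vector. Put $X_i=(Z'Z)^{-1/2}Z'y_i$ and $\mu=(Z'Z)^{1/2}\pi$. Then
$$\begin{pmatrix}X_1\\X_2\end{pmatrix}\sim N\left(\begin{pmatrix}\beta\mu\\ \mu\end{pmatrix},\Sigma\right),\qquad \Sigma=\begin{pmatrix}\Sigma_{11}&\Sigma_{12}\\ \Sigma_{21}&\Sigma_{22}\end{pmatrix}. \tag{1}$$
As in Moreira and Moreira (2019), the positive definite matrix $\Sigma$ is known, and a test is a measurable function of $(X_1,X_2)$ with values in $[0,1]$. Model (1) is also the usual limit problem under weak-instrument asymptotics.

We test $\beta=\beta_0$, $\mu\in\mathbb R^k$, against $\beta\ne\beta_0$, $\mu\ne0$, at level $\alpha\in(0,1)$. A test is *similar* if its null rejection probability is identically $\alpha$. A level-$\alpha$ test is *admissible* if no level-$\alpha$ test has at least the same power at every alternative and higher power at one.

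### 2.2 Canonical form, notation and the two tests

Let $\Sigma_0$ be the covariance matrix of $X_1-\beta_0X_2$, and set
$$B=-\Sigma_0^{-1/2}(\Sigma_{21}-\beta_0\Sigma_{22})\Sigma_0^{-1/2},\qquad S=\Sigma_0^{-1/2}(X_1-\beta_0X_2),\qquad T=\Sigma_0^{-1/2}X_2+BS.$$
The pair $(S,T)$ is an invertible linear function of the data. Its components are independent, with
$$S\sim N(\theta,I_k),\qquad T\sim N(\tau,\Omega),$$
where $\Omega$ is known and positive definite, $\theta=(\beta-\beta_0)\Sigma_0^{-1/2}\mu$, and $\tau=\Sigma_0^{-1/2}\mu+B\theta$. The matrix $B$ is symmetric if and only if $\Sigma_{12}$ is.

Under the null, $\theta=0$ and $\tau$ is arbitrary. The alternatives form the dense subset $t=1/(\beta-\beta_0)\neq0$ of
$$\mathcal V=\{(\theta,\tau):\ \theta\ne0,\ \tau=(tI_k+B)\theta\text{ for some }t\in\mathbb R\}.$$
Power functions are continuous, so we compare them on $\mathcal V$.

We write $|y|$ for the Euclidean norm, $\hat y=y/|y|$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. The unit sphere of $\mathbb R^k$ is $\mathbb S$, and $\sigma$ is its uniform distribution. The upper $\alpha$-quantile of $\chi^2_d$ is $q_d(\alpha)$, and $\rho=q_k(\alpha)^{1/2}$. The two tests are
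$$\varphi^{AR}_\alpha=\mathbf 1\{|S|^2>q_k(\alpha)\},\qquad \varphi^{LM}_\alpha=\mathbf 1\{(S'\hat T)^2>q_1(\alpha)\}.$$
Both are similar.

## 3 Admissibility of the Anderson–Rubin test

### 3.1 A necessary and sufficient condition

**Theorem 3.1.** *Let $k\ge2$ and $\alpha\in(0,1)$.*

1. *If $\Sigma_{12}$ is symmetric, then $\varphi^{AR}_\alpha$ is admissible.*
2. *If $\Sigma_{12}$ is not symmetric, there are a similar test $\varphi$ and a $\delta>0$ such that*
$$E_{\theta,\tau}(\varphi-\varphi^{AR}_\alpha)\ge\delta\, e^{-|\theta|^2/2}\min(|\theta|^2,1)\qquad\text{for all }(\theta,\tau)\in\mathcal V. \tag{2}$$

The criterion depends on neither $\alpha$ nor $\beta_0$. It arises from the identity
$$\theta'A\tau=\theta'AB\theta\qquad\text{for }(\theta,\tau)\in\mathcal V\text{ and }A'=-A. \tag{3}$$
Thus $S'AT$ has mean zero under the null and mean $\theta'AB\theta$ under the alternative. A skew-symmetric $A$ with $\operatorname{tr}(AB)>0$ exists exactly when $B$ is not symmetric. In that case $S'AT$ carries evidence against the null, on average over the directions of $\theta$, that the AR test ignores.

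Most of the proof is devoted to turning this average gain into a gain at every alternative. We first solve the linearized problem of moving rejection probability along the sphere $|S|=\rho$. Linearization says little about distant alternatives, where a slight enlargement of the acceptance region can outweigh all gains. This is the effect behind the admissibility results of Birnbaum (1955) and Stein (1956). In our model, if $|\theta|\to\infty$ while $\tau$ stays bounded, the direction of $S$ concentrates on the real eigenvectors of $B$. These directions form a null set, so an enhancement component of arbitrarily small size can cover them.

### 3.2 For which instrument matrices does the condition hold?

Let $\Xi=E(v_1v_2')$, an $n\times n$ matrix.

**Corollary 3.2.** *If $\Xi$ is symmetric, the AR test is admissible in model (1) for every $Z$. Otherwise it is inadmissible for Lebesgue almost every $Z$.*

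With independent observations, $\Xi$ is diagonal. Hence the AR test is admissible under any form of heteroskedasticity. With dependent observations, $\Xi$ fails to be symmetric as soon as $\operatorname{Cov}(v_{1i},v_{2j})\ne\operatorname{Cov}(v_{1j},v_{2i})$ for one pair $i,j$. This happens, for example, if one error series leads the other.

## 4 Removing the weaknesses without losing power

### 4.1 Recovering the degrees of freedom

Local alternatives under strong instruments correspond to fixed $\theta$ and $|t|\to\infty$. The power of the AR test is then $\Pr(\chi^2_k(|\theta|^2)>q_k(\alpha))$. An efficient two-sided test has limiting power $\Pr(\chi^2_1(|\theta|^2)>q_1(\alpha))$. Define
$$\varepsilon_k=(k-1)e^{-q_k(\alpha)/2}.$$

**Theorem 4.1.** *Suppose that $\Sigma_{12}$ is not symmetric, that every real eigenvalue of $B$ has a one-dimensional eigenspace, and that $\varepsilon_k<\alpha$. For every $\eta>0$ there is a similar test $\varphi^*$ that has strictly higher power than $\varphi^{AR}_\alpha$ on all of $\mathcal V$ and satisfies*
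$$\liminf_{|t|\to\infty}E_{\theta,(tI_k+B)\theta}(\varphi^*)\ \ge\ \Pr\big(\chi^2_1(|\theta|^2)>q_1(\alpha-\varepsilon_k)\big)-\eta$$
*for every $\theta$ outside a finite union of hyperplanes.*

The two conditions on $\Sigma$ hold outside a Lebesgue null set. For fixed $\alpha$ we have $\varepsilon_k=e^{-k/2+o(k)}$.

The construction follows the enhancement scheme closely. For large $|T|$, the directions $\hat\theta$ compatible with $T$ lie near a curve on $\mathbb S$. We use the LM test at a level of about $\alpha-\varepsilon_k$, and also reject if $S$ has a large component in some direction on that curve.

### 4.2 Removing the trap of the score test

In our notation, the failure of the LM test found by Moreira and Ridder (2020) takes the following form. Let $\omega\in\mathbb S$ not be an eigenvector of $B$, and take $t=-\omega'B\omega$ and $\theta=r\omega$. Then $\theta'\tau=0$. As $r\to\infty$, the statistic $S'\hat T$ converges in distribution to
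$$N\big(0,\ 1+\omega'\Omega\omega/|(tI_k+B)\omega|^2\big).$$
The limiting power is therefore below one, and it is close to $\alpha$ for suitable $\Sigma$.

Let $J=|S|^2-(S'\hat T)^2$. Kleibergen (2005) suggested dividing the level between the LM test and a test based on $J$. A fixed division costs power under strong instruments. We instead set
$$\varepsilon_T=\varepsilon/\langle T\rangle^2,\qquad \varepsilon_T'=2\varepsilon_T^2(1-\alpha-\varepsilon_T),\qquad m=q_{k-1}(1/2),$$
and define, for small $\varepsilon>0$,
$$\varphi^{\dagger}_{\alpha,\varepsilon}=\begin{cases}\varphi^{LM}_{\alpha-\varepsilon_T-\varepsilon_T'}&\text{if }J\le m,\\ \varphi^{LM}_{\alpha+\varepsilon_T}&\text{if }m<J\le q_{k-1}(\varepsilon_T^2),\\ 1&\text{if }J>q_{k-1}(\varepsilon_T^2).\end{cases}$$
The last line is the enhancement component. The exchange of level between the first two lines produces the gain that pays for it.

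**Theorem 4.2.** *Let $k\ge2$, $\alpha\in(0,1)$ and $\Sigma$ be arbitrary. For all sufficiently small $\varepsilon>0$, the test $\varphi^\dagger_{\alpha,\varepsilon}$ is similar and satisfies:*

1. *$E_{\theta,\tau}(\varphi^\dagger_{\alpha,\varepsilon})>E_{\theta,\tau}(\varphi^{LM}_\alpha)$ for every $\theta\ne0$ and every $\tau\in\mathbb R^k$;*
2. *$\inf\{E_{\theta,\tau}(\varphi^\dagger_{\alpha,\varepsilon}):(\theta,\tau)\in\mathcal V,\ |\theta|\ge r\}\to1$ as $r\to\infty$.*

*In particular, the LM test is inadmissible.*

**Remark 4.3.** Part 1 uses no relation between $\theta$ and $\tau$. It thus also covers the Gaussian limit problem for the score test of a scalar parameter in a nonlinear moment model, whenever $\Omega$ is nonsingular.

## 5 Numerical illustration

Take $\alpha=0.05$. Then $\varepsilon_5\approx0.016$, $\varepsilon_{10}\approx0.00095$ and $\varepsilon_{20}\approx3\cdot10^{-6}$. For $k=10$ and $|\theta|^2=10$, the AR test has power $0.54$, and an efficient test has limiting power $0.885$. For small $\eta$, the test in Theorem 4.1 has limiting power above $0.88$, while being more powerful than the AR test at every alternative.

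## 6 Conclusion

In the Gaussian model with one endogenous regressor and known $\Sigma$, admissibility of the AR test is equivalent to symmetry of $\Sigma_{12}$, and the LM test is never admissible when $k\ge2$. Without symmetry and with many instruments, nearly all of the efficiency loss of the AR test can generically be avoided at no cost elsewhere.

The modification of the LM test is explicit up to the choice of $\varepsilon$. The tests dominating the AR test are randomized and involve constants obtained by compactness. Their gains under weak instruments may be very small, and we have not quantified how strong the instruments must be for the limit in Theorem 4.1 to be approached.

# Appendices

The positive constants $c,C,\delta$ may change from line to line. They do not depend on $\theta$, $\tau$ or the data.

## A Proofs for results in Section 3

**Proof of Theorem 3.1, Part 1.** Let $\varphi$ have level $\alpha$ and power at least that of $\varphi^{AR}_\alpha$ on $\mathcal V$. Put $h=\varphi-\varphi^{AR}_\alpha$. Let $e_1,\dots,e_k$ be an orthonormal basis of eigenvectors of $B$. Then $(se_i,0)\in\mathcal V$ for $s\ne0$. Continuity and the level constraint give $E_{0,0}h=0$.

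Each function $s\mapsto E_{se_i,0}h$ therefore has a minimum at $0$, so its second derivative $E_{0,0}[h\,((e_i'S)^2-1)]$ is nonnegative. Summing over $i$ and using $E_{0,0}h=0$ gives $E_{0,0}[h\,(|S|^2-\rho^2)]\ge0$. The integrand is nonpositive, so $h=0$ almost everywhere. ∎

### A.1 The linearized problem

In this subsection $\rho>0$ is arbitrary. For $G\in C(\mathbb S)$ define
$$u_G(\theta)=\int G(\omega)e^{\rho\theta'\omega}\,\sigma(d\omega).$$
We use three standard facts.

- **(U1)** If $P$ is a homogeneous harmonic polynomial of degree $d$, then $u_P(\theta)=j_d(|\theta|)P(\theta)$ by the Funk–Hecke formula. Here $j_d(r)$ is a positive multiple of $r^{-\nu}I_\nu(\rho r)$, where $\nu=k/2-1+d$ and $I_\nu$ is the modified Bessel function. Thus $j_d$ is smooth, even and positive, and $j_d(r)\asymp j_0(r)/(1+r)^d$ for $r\geq 0$.
- **(U2)** If $|\theta_n|\to\infty$, $\hat\theta_n\to\omega$ and $G_n\to G$ uniformly, then $u_{G_n}(\theta_n)/j_0(|\theta_n|)\to G(\omega)$.
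- **(U3)** The class of functions $u_G$ is closed under translations of $\theta$.

Put
$$w(\theta)=\min(|\theta|^2,1)\,j_0(|\theta|),\qquad z(\tau)=\tau/\langle\tau\rangle.$$
A *pair* $(H,A)$ consists of an $H\in C(\mathbb S)$ orthogonal in $L^2(\sigma)$ to the affine functions and a skew-symmetric matrix $A$. The transform $u_G$ of $G(\omega)=H(\omega)+\omega'Az(\tau)$ is
$$L_{H,A}(\theta,\tau)=u_H(\theta)+j_1(|\theta|)\,\theta'A\tau/\langle\tau\rangle.$$
Since $u_H$ and its gradient vanish at $0$, (U1) and (3) give
$$|L_{H,A}|\le C(\|H\|_\infty+\|A\|)\,w\qquad\text{on }\mathcal V. \tag{4}$$

Let $\mathcal E\subseteq\mathbb S$ be the set of real unit eigenvectors of $B$. It is closed, and it is $\sigma$-null if $B$ is not symmetric. On $\mathcal V$,
$$|\tau|\ge|\theta|\operatorname{dist}(B\hat\theta,\mathbb R\hat\theta), \tag{5}$$
and the distance on the right vanishes only for $\hat\theta\in\mathcal E$. For $z\in\mathbb S$ let
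$$\Gamma(z)=\mathcal E\cup\{\omega\in\mathbb S:\ z=a\omega+bB\omega\text{ for some }a\in\mathbb R,\ b\ge0\}.$$
Then $\pm z\in\Gamma(z)$, and $\hat\theta\in\Gamma(\hat\tau)$ whenever $(\theta,\tau)\in\mathcal V$ and $\tau\ne0$. The set $\{(\omega,z):\omega\in\Gamma(z)\}$ is closed, because $\omega$ and $B\omega$ are linearly independent for $\omega\notin\mathcal E$.

The next lemma uses the classical integral representation of products of Mathieu functions (Whittaker and Watson, 1927, Chapter 19). We derive what is needed.

**Lemma A.1.** *Let $k=2$. Let $\mathcal C$ contain the origin and be either a hyperbola or a union of two non-perpendicular lines crossing at a point $p\ne0$. Then there are $G\in C(\mathbb S)$ and $\delta>0$ such that $u_G(0)=0$ and $u_G\ge\delta w$ on $\mathcal C$.*

*Proof.* **Two lines.** Call the line through the origin the first line. Since the lines are not perpendicular, there is a harmonic quadratic form $P_1$ that vanishes in the direction of the first line and is positive in the direction of the second. Let $P_2$ be a harmonic quadratic form that is positive in the direction of the first line. Consider
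$$u_{P_1}(\theta-p)+\varepsilon u_{P_2}(\theta),$$
which has the required form by (U3).

On the first line, the first term vanishes and the second is at least $c\varepsilon w$. On the second line near $p$, the first term is nonnegative and the second is positive. On the rest of the second line, the first term is at least $cj_0(|\theta|)$ and the second is at least $-C\varepsilon j_0(|\theta|)$. A small $\varepsilon$ gives the claim.

**A hyperbola.** Let $p$ be its center. In its principal axes, introduce elliptic coordinates
$$\theta=p+d(\cosh\xi\cos\eta,\ \sinh\xi\sin\eta),$$
with $d>0$ chosen so that the two branches are $\eta=\eta_0$ and $\eta=\pi-\eta_0$, with $\xi\in\mathbb R$ and $0<\eta_0<\pi/2$. Put $h=\rho d$ and $\omega=(\cos\phi,\sin\phi)$. Then $e^{\rho(\theta-p)'\omega}=e^{hf}$, where
$$f=\cosh\xi\cos\eta\cos\phi+\sinh\xi\sin\eta\sin\phi.$$
Differentiation gives $f_{\phi\phi}=f_{\eta\eta}=-f_{\xi\xi}$ and
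$$f_\phi^2+\cos^2\phi=f_\eta^2+\cos^2\eta=\cosh^2\xi-f_\xi^2.$$
Hence
$$(\partial_\phi^2+h^2\cos^2\phi)e^{hf}=(\partial_\eta^2+h^2\cos^2\eta)e^{hf}=(-\partial_\xi^2+h^2\cosh^2\xi)e^{hf}. \tag{6}$$

Let $y_0,y_1,\dots$ be the Neumann eigenfunctions of $-\partial_\phi^2-h^2\cos^2\phi$ on $[0,\pi/2]$, extended to even $\pi$-periodic functions. Their eigenvalues satisfy $-h^2<a_0<a_1<\cdots$, and we may take $y_0>0$. Set $U_n=\int_0^{2\pi}y_n(\phi)e^{hf}d\phi$. This function is even in $\eta$ and in $\xi$. By (6) and integration by parts it solves the same equation in $\eta$ as $y_n$. Therefore
$$U_n=y_n(\eta)Y_n(\xi),\qquad Y_n''=(h^2\cosh^2\xi+a_n)Y_n,\qquad Y_n'(0)=0.$$
Uniqueness of Laplace transforms gives $Y_n\not\equiv0$. We rescale $U_n$ so that $Y_n(0)=1$. The coefficient in the equation is positive, so $Y_n>0$.

Infinitely many $n$ satisfy $y_n(\eta_0)\ne0$. Otherwise, eigenfunction expansion would express evaluation at $\eta_0$, on smooth functions compactly supported in $(0,\pi/2)$, as integration against a continuous function. Choose two such indices $0<n_1<n_2$. Since $y_n(\pi-\eta_0)=y_n(\eta_0)$, every linear combination of $Y_0,Y_{n_1},Y_{n_2}$ is the restriction to $\mathcal C$ of some $u_G$. Also $Y_0\asymp j_0(|\theta|)$ on $\mathcal C$, because $y_0>0$.

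For $l<n$, the Wronskian identity gives
$$(Y_n/Y_l)'(\xi)=(a_n-a_l)\,Y_l(\xi)^{-2}\int_0^\xi Y_lY_n>0\qquad(\xi>0).$$
Put $Q_i=Y_{n_i}/Y_0$. Then $Q_2'/Q_1'$ is a positive multiple of the mean of the strictly increasing function $Y_{n_2}/Y_{n_1}$ over $[0,\xi]$, with weight $Y_0Y_{n_1}$. It is therefore strictly increasing.

Let $\xi_0$ be the value of $|\xi|$ at the origin, and let $\lambda=(Q_2'/Q_1')(\xi_0)$, read as a limit if $\xi_0=0$. The function
$$u=Y_0\,\big[Q_2-Q_2(\xi_0)-\lambda(Q_1-Q_1(\xi_0))\big]$$
is nonnegative on $\mathcal C$ and vanishes only where $|\xi|=\xi_0$. Its zeros are the origin and at most three further points $\theta_i$. The bracket increases with $|\xi|$ beyond $\xi_0$. Thus $u\ge cj_0(|\theta|)$ on $\mathcal C$ outside any neighborhood of the zeros.

Let $a$ be a tangent vector to $\mathcal C$ at the origin. The functions $1,\omega_1,\omega_2,(a'\omega)^2$ and $e^{\rho\theta_i'\omega}$ are linearly independent on the circle. Indeed, continue a linear relation analytically in $\zeta=e^{i\phi}$, and let $\zeta\to\infty$ in the direction of a longest $\theta_i$ with nonzero coefficient. That exponential dominates all other terms, so no exponential can occur. The remaining four functions are clearly independent.

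We can therefore choose $\tilde G$ such that $u_{\tilde G}$ has value and gradient zero at the origin, has a positive second derivative there in direction $a$, and equals $1$ at each $\theta_i$. For small $\varepsilon$, the function $u+\varepsilon u_{\tilde G}$ has the required properties. ∎

**Proposition A.2.** *If $B$ is not symmetric, there are finitely many pairs $(H_i,A_i)$, a smooth partition of unity $(\chi_i)$ on the closed unit ball, and a $\delta>0$ such that*
$$\sum_i\chi_i(z(\tau))\,L_{H_i,A_i}(\theta,\tau)\ge\delta w(\theta)\qquad\text{on }\mathcal V. \tag{7}$$

*Proof.* Call a point $z_0$ of the closed unit ball *good* if there are a pair and a $\delta>0$ such that $L_{H,A}\ge\delta w$ at all points of $\mathcal V$ with $z(\tau)$ in some neighborhood of $z_0$. By compactness it suffices to show that every point is good.

**Step 1: $|z_0|=1$, any $k$.** Take $\omega\notin\mathcal E\cup\{\pm z_0\}$. A representation $z_0=a\omega+bB\omega$, if it exists, is unique and has $b\ne0$. So one of $\pm\omega$ lies outside $\Gamma(z_0)$, and there is a closed spherical cap $D$ disjoint from $\Gamma(z_0)$.

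Write $x=z_0'\omega$, as a function on $\mathbb S$, and choose $x_1<1$ with $|x|\le x_1$ on $D$. Let $p_-$ be a continuous probability density supported in $D$. Let $p_+$ be a continuous probability density supported in $\{|x|>x_1\}$, positive at $\pm z_0$, and giving $x$ the same mean as $p_-$. Put $G_0=p_+-p_-$.

For strictly convex $f$ we have $\int f(x)G_0\,d\sigma>0$, as one sees by subtracting the affine function that agrees with $f$ at $\pm x_1$. Apply this to $e^{sx}$, $s\neq0$, and to $x^2$, and use (U2). It follows that $u_{G_0}\ge\delta w$ on the line $\mathbb Rz_0$.

Choose a continuous $G_1$ that equals $1$ outside $D$ and is orthogonal to $1$ and $x$. For small $\varepsilon$, the function $G=G_0+\varepsilon G_1$ is positive on $\Gamma(z_0)$ and still satisfies $u_G\ge\delta w$ on $\mathbb Rz_0$. Its projection on the affine functions is $v'\omega$ with $v\perp z_0$. Hence $G=H+\omega'Az_0$ for a pair with $A=vz_0'-z_0v'$.

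Let $(\theta_n,\tau_n)\in\mathcal V$ with $z(\tau_n)\to z_0$. Passing to subsequences, there are two cases.

- If $|\theta_n|\to\infty$ and $\hat\theta_n\to\omega$, then $\omega\in\Gamma(z_0)$ and $L_{H,A}/w\to G(\omega)>0$.
- If $\theta_n$ is bounded, then $\hat\theta_n\to\pm z_0$. By (3), the term involving $A$ is $o(|\theta_n|^2)$. Since $u_H=u_G$ on $\mathbb Rz_0$, we get $\liminf L_{H,A}/w\ge\delta$.

Thus $z_0$ is good.

**Step 2: $z_0=z(\tau_0)$ and $k=2$.** Choose a skew-symmetric $K$ with $\kappa=\operatorname{tr}(KB)/2>0$. Put $b(\theta)=\theta'KB\theta$ and $P(\theta)=\kappa|\theta|^2-b(\theta)$. Then $P$ is harmonic, and $\mathcal V=\{(\theta,\tau):\theta\ne0,\ \theta'K\tau=b(\theta)\}$. For $\lambda>0$ we have on $\mathcal V$
$$L_{\lambda P,K}=\lambda\kappa j_2|\theta|^2+(j_1/\langle\tau\rangle-\lambda j_2)\,b(\theta). \tag{8}$$
The first term is at least $c\lambda w$.

(a) If $b$ is positive semidefinite, choose $\lambda$ so small that the second term is nonnegative for $\tau$ near $\tau_0$.

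(b) If $\tau_0=0$, take $\lambda=j_1(0)/j_2(0)$. Then $|j_1-\lambda j_2|\le Cj_0\min(|\theta|^2,|\theta|^{-1})$. On $\mathcal V$ we also have $|b(\theta)|\le C\min(|\theta|^2,|\theta||\tau|)$. The second term of (8) is therefore bounded in modulus by $C|\tau|w$ for $|\tau|\le1$, and $z_0$ is good.

(c) In the remaining case, $b$ is indefinite and $\tau_0\ne0$. The zero set of $b$ consists of two lines, which are not perpendicular because $\kappa\ne0$. Their four unit vectors form $\mathcal E$. The conic $\mathcal C=\{\theta:b(\theta)=\theta'K\tau_0\}$ has these four asymptotic directions and has center different from $0$. It passes through $0$ with tangent $\tau_0$.

Take $G$ from Lemma A.1. The restriction of $u_G$ to $\mathcal C$ attains its minimum $0$ at the origin, so $\nabla u_G(0)\perp\tau_0$. Consequently $G=H+\omega'Az_0$ for a pair $(H,A)$.

Let $(\theta_n,\tau_n)\in\mathcal V$ with $\tau_n\to\tau_0$. Along subsequences, there are three cases.

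- If $\theta_n\to\theta\ne0$, then $\theta\in\mathcal C$.
- If $|\theta_n|\to\infty$, then $\hat\theta_n\to\omega\in\mathcal E$ by (5), and $L_{H,A}/w\to G(\omega)$.
- If $\theta_n\to0$, then $\hat\theta_n\to\pm\hat\tau_0$. By (3) and Taylor's formula, $L_{H,A}/w$ has a limit that does not depend on the sequence.

In each case the limit of $L_{H,A}/w$ is also a limit of $u_G/w$ along $\mathcal C\setminus\{0\}$, so it is at least $\delta$. Thus $z_0$ is good. Steps 1 and 2 prove the proposition for $k=2$.

**Step 3: $|z_0|<1$ and $k\ge3$.** There is a plane invariant under $B'$ on which $B'$ is not symmetric. If $B'$ has a nonreal eigenvalue, take the associated real plane. If it has a nontrivial Jordan block for a real eigenvalue, take a Jordan chain of length two. Otherwise $B'$ is diagonalizable over $\mathbb R$ and has two non-orthogonal eigenvectors with different eigenvalues, and we take their span.

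Let $\Pi$ be the orthogonal projection on this plane. Since $\Pi B=\Pi B\Pi$, we have $\Pi\tau=(tI_k+\Pi B\Pi)\Pi\theta$ on $\mathcal V$. The case $k=2$, applied to $\Pi B\Pi$ on the plane, provides a bounded continuous function
$$G_2(\omega,\tau)=\sum_i\chi_i(z(\tau))\,[H_i(\omega)+\omega'A_iz(\tau)].$$
With $s=|\Pi\omega|$, define on $\mathbb S\times\mathbb R^k$
$$G(\omega,\tau)=s\,G_2(\Pi\omega/s,\ s\Pi\tau)+\varepsilon(2/k-s^2),$$
where the first term is $0$ for $s=0$.

Given $\omega-\Pi\omega$, the vector $\Pi\omega/s$ is uniform on the unit circle of the plane. The two-dimensional inequality (7), applied at $(s\Pi\theta,s\Pi\tau)$, therefore yields on $\mathcal V$
$$u_{G(\cdot,\tau)}(\theta)\ge\delta\min(|\Pi\theta|^2,1)\int s^3e^{\rho\theta'\omega}d\sigma+\varepsilon j_2(|\theta|)\big(2|\theta|^2/k-|\Pi\theta|^2\big).$$
If $|\Pi\theta|^2\le|\theta|^2/k$, the second term is at least $c\varepsilon w$. Otherwise the first is at least $cw$ by (U2) and compactness, and the second is at least $-C\varepsilon w$. For small $\varepsilon$ we thus have $u_{G(\cdot,\tau)}\ge\delta w$ on $\mathcal V$.

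The same conditioning shows that $G(\cdot,\tau)$ has mean zero, and that its first moment is a skew-symmetric matrix, continuous in $\tau$, applied to $\tau$. So $G(\cdot,\tau)=H_\tau+\omega'A_\tau z(\tau)$ for pairs depending continuously on $\tau$. By (4), the pair $(H_{\tau_0},A_{\tau_0})$ shows that $z(\tau_0)$ is good. ∎

### A.2 From the linearized problem to a test

The next lemma replaces the unknown $\tau$ by the observed $T$, and adds the enhancement component.

**Lemma A.3.** *If $B$ is not symmetric, there are a bounded continuous $g:\mathbb S\times\mathbb R^k\to\mathbb R$ and constants $\delta,M>0$ and $\gamma\in(0,1)$ such that:*

1. *$\int g(\omega,y)\,\sigma(d\omega)=0$ for every $y$;*
2. *$E_\tau u_{g(\cdot,T)}(\theta)\ge\delta w(\theta)$ on $\mathcal V$;*
3. *$g(\omega,y)\ge\delta$ whenever $(\theta,\tau)\in\mathcal V$, $|\theta|\ge M$, $|y-\tau|\le\gamma|\theta|$ and $|\omega-\hat\theta|\le\gamma$.*

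*Proof.* Let $\delta_0$ be the constant in (7), and put $G(\omega,z)=\sum_i\chi_i(z)[H_i(\omega)+\omega'A_iz]$. The continuous functions
$$E_\tau\chi_i(z(T))-\chi_i(z(\tau))\qquad\text{and}\qquad\langle\tau\rangle E_\tau[\chi_i(z(T))/\langle T\rangle]-\chi_i(z(\tau))$$
vanish at infinity by dominated convergence.

Functions with smooth, compactly supported Fourier transform are dense in the Schwartz space. Each of them has the form $\tau\mapsto E_\tau f(T)$ for a Schwartz function $f$. Adding suitable Schwartz functions to $\chi_i\circ z$ and to $(\chi_i\circ z)/\langle\cdot\rangle$, we thus obtain $f_i$ and $e_i$ such that $E_\tau f_i(T)$ and $\langle\tau\rangle E_\tau e_i(T)$ are uniformly as close to $\chi_i(z(\tau))$ as we wish. Set
$$g_0(\omega,y)=\sum_i\Big\{f_i(y)H_i(\omega)+\omega'A_i\big[y\,e_i(y)-\Omega\nabla e_i(y)\big]\Big\}.$$
Gaussian integration by parts gives $E_\tau[Te_i(T)-\Omega\nabla e_i(T)]=\tau E_\tau e_i(T)$. By (4) and (7), a close enough approximation makes $g_0$ satisfy Property 2 with constant $\delta_0/2$. Moreover, $g_0$ is bounded, satisfies Property 1, and $g_0(\omega,y)-G(\omega,z(y))\to0$ uniformly in $\omega$ as $|y|\to\infty$.

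Since $\mathcal E$ is closed and null, there is a continuous $p\ge0$ on $\mathbb S$ that equals $\|g_0\|_\infty+2$ near $\mathcal E$ and has arbitrarily small integral. Let $\tilde p$ be $p$ minus its projection on the affine functions. For any $\eta\in(0,1)$ we can arrange that $\tilde p\ge p-\eta$ and $\int|\tilde p|\,d\sigma\le\eta$. Then $u_{\tilde p}\ge-C\eta w$, by Taylor's formula for $|\theta|\le1$ and by $\tilde p\ge-\eta$ for $|\theta|>1$. For small $\eta<\delta_0/2$, the function $g=g_0+\tilde p$ has Properties 1 and 2.

For Property 3, take $(\theta_n,\tau_n)\in\mathcal V$ with $|\theta_n|\to\infty$, $|y_n-\tau_n|=o(|\theta_n|)$ and $\omega_n-\hat\theta_n\to0$. We may assume that $\hat\theta_n\to\omega$ and $z(\tau_n)\to z$.

If $\omega\in\mathcal E$, then eventually $g(\omega_n,y_n)\ge1$. Otherwise (5) gives $|\tau_n|\ge c|\theta_n|$, so $|y_n|\to\infty$ and $z(y_n)\to z$. By (7) and (U2) we have $G(\omega,z)\ge\delta_0$. Hence $\liminf g(\omega_n,y_n)\ge\delta_0-\eta$. Property 3 follows for small $\delta,\gamma$ and large $M$. ∎

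**Proof of Theorem 3.1, Part 2.** Rescale $g$ so that $|g|\le1/2$. For small $\varepsilon$, put $\rho_\pm=q_k(\alpha\mp\varepsilon)^{1/2}$. The shells
$$D_-=\{\rho_-<|S|\le\rho\},\qquad D_+=\{\rho<|S|\le\rho_+\}$$
both have null probability $\varepsilon$. Let $R_\pm$ have the null distribution of $|S|$ given $D_\pm$, and let $r_\pm=ER_\pm=\rho+O(\varepsilon)$.

For fixed $T$, write $g_v(\omega)=g(\omega,T)+v'\omega$, with positive and negative parts $g_v^\pm$. The map
$$v\mapsto\frac k\rho\int\omega\,\big[(\rho-r_-)g_v^++(r_+-\rho)g_v^-\big]\,d\sigma$$
is a contraction of $\{|v|\le1/2\}$ for small $\varepsilon$. Its fixed point $v=v(T)$ is measurable and is $O(\varepsilon)$ uniformly in $T$. It satisfies
$$\int\omega\,(r_-g_v^+-r_+g_v^-)\,d\sigma=\rho\int\omega\,g(\omega,T)\,d\sigma. \tag{9}$$
Define
$$\varphi=\varphi^{AR}_{\alpha-\varepsilon}+g_v^+(\hat S)\mathbf 1_{D_-}+\big(1-g_v^-(\hat S)\big)\mathbf 1_{D_+}.$$
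This is a test, and it is similar because $\int g_v\,d\sigma=0$. Furthermore,
$$E_{\theta,\tau}(\varphi-\varphi^{AR}_\alpha)=\varepsilon e^{-|\theta|^2/2}E_\tau W(\theta,T),\qquad W=\int\big[g_v^+\,Ee^{R_-\theta'\omega}-g_v^-\,Ee^{R_+\theta'\omega}\big]d\sigma.$$

Let $|\theta|\ge M$ and let $\varepsilon$ be small. On the event $|T-\tau|\le\gamma|\theta|$, Property 3 gives $g_v\ge\delta/2$ on the cap $|\omega-\hat\theta|\le\gamma$. Hence, on this event,
$$W\ge c\,e^{\rho_-(1-\gamma^2/8)|\theta|}-e^{\rho_+(1-\gamma^2/2)|\theta|}.$$
The complementary event has probability at most $Ce^{-c|\theta|^2}$, and on it $W\ge-e^{\rho_+|\theta|}$. So there is an $M'$, the same for all small $\varepsilon$, such that $E_\tau W\ge1$ on $\mathcal V\cap\{|\theta|\ge M'\}$.

Now let $|\theta|\le M'$. By (9), the difference $W(\cdot,T)-u_{g(\cdot,T)}$ has value and gradient zero at the origin. Its Hessian is $O(\varepsilon)$ on this ball, uniformly in $T$. Property 2 gives $E_\tau W\ge\delta w-C\varepsilon|\theta|^2$. Fixing a small $\varepsilon$ proves (2). ∎

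**Proof of Corollary 3.2.** The matrix $\Sigma_{12}$ is symmetric if and only if $Z'(\Xi-\Xi')Z=0$. If $\Xi\ne\Xi'$, the $(1,2)$ entry of this product is a nonzero polynomial in $Z$, so it vanishes only on a null set. Apply Theorem 3.1. ∎

## B Proofs for results in Section 4

**Proof of Theorem 4.1.** Let $\varphi$ and $\delta$ be as in (2). If $q_1(\alpha-\varepsilon_k)\ge\rho^2$, the AR test already attains the asserted bound, and $\varphi^*=\varphi$ suffices. Otherwise, fix $\ell_0,\ell_1$ with
$$q_1(\alpha-\varepsilon_k)^{1/2}<\ell_0<\ell_1<\rho.$$
Below, $P_0$ and $E_0$ refer to $S\sim N(0,I_k)$.

**Step 1: the enhancement component.** Call $z\in\mathbb S$ *regular* if it lies outside the range of $B-\lambda I_k$ for every real eigenvalue $\lambda$. By assumption these ranges are hyperplanes. The adjugate $\operatorname{adj}(B-\lambda I_k)$ has the corresponding hyperplane as its kernel and the eigenspace as its range.

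For regular $z$, the polynomial curve $t\mapsto\operatorname{adj}(tI_k+B)z$ therefore never vanishes. Its leading term is $t^{k-1}z$. Its normalization $\omega_z(t)$ extends to $t\in[-\infty,\infty]$, has endpoints in $\{\pm z\}$, and is jointly continuous in $(t,z)$. Moreover,
$$\Gamma(z)\subseteq\{\pm\omega_z(t):t\in[-\infty,\infty]\}. \tag{10}$$

We bound the maximum of $\omega_z(t)'S$ by counting crossings, as in Davies (1977). Rice's formula states that, for a smooth curve $\omega(t)$ of length $\Lambda$ on $\mathbb S$, the expected numbers of upcrossings and of downcrossings of a level $u$ by $\omega(t)'S$ under $P_0$ both equal $\Lambda e^{-u^2/2}/(2\pi)$. Here there are almost surely at most $k-1$ zeros, so $\Lambda\le(k-1)\pi$. Thus, for $u>0$,
$$P_0\Big(\max_t|\omega_z(t)'S|>u,\ |z'S|\le u\Big)\le(k-1)e^{-u^2/2}.$$

For small $\gamma>0$ and large $R_0>\rho$, put
$$F_z=\Big\{\max_t|\omega_z(t)'S|>\rho-\gamma\Big\}\cup\{|S|>R_0\}.$$
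Then $P_0(F_z\cup\{|z'S|>\ell_0\})\le\alpha$ for every regular $z$. Let $\ell(z)\le\ell_0$ be the smallest number for which $F_z\cup\{|z'S|>\ell(z)\}$ has null probability exactly $\alpha$. Let $\psi_z(S)$ be the indicator of this event. The difference $h_z=\psi_z-\varphi^{AR}_\alpha$ is even in $S$ and has null mean zero.

**Step 2: alternatives parallel to $z$.** Put $x=|z'S|$. On $\{x>\ell(z)\}$ we have $h_z\ge0$. On its complement, $h_z\le0$ unless $\rho-\gamma<|S|\le\rho$. Hence
$$\begin{aligned}e^{s^2/2}E_{sz}h_z&=E_0\big[h_z\,(\cosh sx-\cosh s\ell(z))\big]\\&\ge P_0(x>\ell_1,\,|S|\le\rho)(\cosh s\ell_1-\cosh s\ell_0)-P_0(\rho-\gamma<|S|\le\rho)(\cosh s\ell_0-1).\end{aligned}$$
Since $\cosh s\ell_1-1\ge(\ell_1/\ell_0)^2(\cosh s\ell_0-1)$, this is nonnegative for all $s$ and $z$ once $\gamma$ is small. Fix such a $\gamma$, and fix $R_0$.

**Step 3: switching for large $|T|$.** Let $\mathcal K$ be a Borel set whose closure consists of regular directions, and let $\eta'>0$. We claim that, for large $R$,
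$$E_{\theta,\tau}\big[h_{\hat T}(S)\mathbf 1\{\hat T\in\mathcal K,\ |T|>R\}\big]\ge-\eta' e^{-|\theta|^2/2}\min(|\theta|^2,1)\qquad\text{on }\mathcal V. \tag{11}$$

There is a $\gamma'>0$ with the following property. If $(\theta,\tau)\in\mathcal V$, $|T-\tau|\le\gamma'|\theta|$ and $\hat T\in\mathcal K$, then $\hat\theta$ is within $\gamma/(2R_0)$ of some $\pm\omega_{\hat T}(t)$. To see this, take sequences with $\gamma'\to0$, $\hat\theta\to\omega$ and $\hat T\to z$. Either $\omega\in\mathcal E$, or (5) gives $\hat\tau\to z$. In both cases $\omega\in\Gamma(z)$, and the property follows from (10) and continuity.

For such $T$, acceptance by $\psi_{\hat T}$ implies $\hat\theta'S\le\rho-\gamma/2$. Its conditional acceptance probability is thus at most $e^{(\rho-\gamma/2)|\theta|-|\theta|^2/2}$. That of the AR test is at least $ce^{(\rho-\gamma/4)|\theta|-|\theta|^2/2}$. So these $T$ contribute a nonnegative amount when $|\theta|$ is large.

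The event $|T-\tau|>\gamma'|\theta|$ contributes at least $-Ce^{-c|\theta|^2}e^{R_0|\theta|-|\theta|^2/2}$, because acceptance always implies $|S|\le R_0$. This proves (11) for $|\theta|\ge M$, with $M$ independent of $R$.

For $|\theta|\le M$, the gradient of the even function $\theta\mapsto E_\theta h_z$ is bounded by $C|\theta|$. Step 2 gives $E_\theta h_z\ge-C|\theta|^2\min_\pm|\hat\theta\pm z|$. Also $\min_\pm|\hat\theta\pm\hat T|\le2|T-t\theta|/|T|$, and $E_\tau|T-t\theta|$ is bounded for $|\theta|\le M$. The left side of (11) is therefore at least $-C|\theta|^2/R$, which proves the claim.

**Step 4: the test.** Choose a locally finite partition $\mathcal K_1,\mathcal K_2,\dots$ of the regular directions into sets as in Step 3. Fix $\lambda\in(0,1)$, and choose $R_i$ so that (11) holds for $\mathcal K_i$ with $\eta'=2^{-i}\lambda\delta$. Set
$$\varphi^*=\lambda\varphi+(1-\lambda)\Big[\varphi^{AR}_\alpha+\sum_{i\ge1}h_{\hat T}(S)\mathbf 1\{\hat T\in\mathcal K_i,\ |T|>R_i\}\Big].$$
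This is a similar test. By (2) and (11), its power exceeds that of the AR test by at least $\lambda^2\delta e^{-|\theta|^2/2}\min(|\theta|^2,1)$ on $\mathcal V$.

If $\hat\theta$ is regular and $|t|\to\infty$, then $|T|\to\infty$ and $\hat T$ approaches $\{\pm\hat\theta\}$ in probability. With probability tending to one, the bracket then equals $\psi_{\hat T}\ge\mathbf 1\{|\hat T'S|>\ell_0\}$. The lower limit of the power is therefore at least $(1-\lambda)\Pr(\chi^2_1(|\theta|^2)>\ell_0^2)$. This probability is Lipschitz in $\ell_0$, uniformly in $\theta$. Taking $\lambda$ small and $\ell_0$ close to $q_1(\alpha-\varepsilon_k)^{1/2}$ completes the proof. ∎

**Proof of Theorem 4.2.** Put $x=|S'\hat T|$ and $\ell=q_1(\alpha)^{1/2}$. Under the null and given $T$, the variables $x^2$ and $J$ are independent, with distributions $\chi^2_1$ and $\chi^2_{k-1}$. The rejection region of $\varphi^\dagger_{\alpha,\varepsilon}$ arises from that of the LM test by three changes:

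- a set of conditional null probability $\varepsilon_T/2$ is added, namely $\{J>m\}$ times an interval of $x$ within $C\varepsilon_T$ of $\ell$;
- a further set of probability $\varepsilon_T'/2$ is added, on which $J>m$;
- a set of probability $(\varepsilon_T+\varepsilon_T')/2$ is removed, namely $\{J\le m\}$ times an interval of $x$ within $C\varepsilon_T$ of $\ell$.

In particular, the test is similar.

**Part 1.** Let $a=|\theta'\hat T|$ and $b=(|\theta|^2-a^2)^{1/2}$. Given $T$, the likelihood ratio of $(x,J)$ is $e^{-|\theta|^2/2}\cosh(ax)\Psi(b^2J)$. Here $\Psi(r^2)$ is the mean of $\cosh(r\omega_1)$ over the unit sphere of $\mathbb R^{k-1}$, so $\Psi$ is increasing.

Let $\Psi_+(b)$ and $\Psi_-(b)$ be the null means of $\Psi(b^2J)$ given $J>m$ and given $J\le m$, respectively. Then $1\le\Psi_-(b)\le e^{Cb^2}$, and
$$\frac{\Psi_+(b)}{\Psi_-(b)}=\frac{\Pr(\chi^2_{k-1}(b^2)>m)}{\Pr(\chi^2_{k-1}(b^2)\le m)}\ge e^{c_1b^2}$$
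for some $c_1>0$. Indeed, the logarithm of this ratio divided by $b^2$ is positive and continuous for $b>0$, and has positive limits at $0$ and at $\infty$.

Let $D(T)$ be $e^{|\theta|^2/2}$ times the conditional power gain. The three changes give
$$2D(T)\ge\varepsilon_T\cosh((\ell-C\varepsilon_T)a)\,\Psi_++\varepsilon_T'\Psi_--(\varepsilon_T+\varepsilon_T')\cosh((\ell+C\varepsilon_T)a)\,\Psi_-.$$
Use $|\partial_u\log\cosh(ua)|\le|u|a^2$, the bound $\cosh u-1\le u^2\cosh u$, and $\varepsilon_T'\le2\varepsilon_T^2$. With $\zeta=|\theta|^2/\langle T\rangle^2$, we obtain
$$2D(T)\ge\varepsilon_T\cosh(\ell a)\,\Psi_-(b)\,\big[e^{c_1b^2-C_1\varepsilon\zeta}-e^{C_1\varepsilon\zeta}\big]. \tag{12}$$
All constants in this proof are independent of small $\varepsilon$. The bracket is negative only if $c_1b^2<2C_1\varepsilon\zeta$. Hence, for every $T\neq0$,
$$D(T)\ge-\varepsilon_T\cosh(\ell|\theta|)\,(e^{C\varepsilon\zeta}-1). \tag{13}$$

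Let $\mathcal T=\{y:\operatorname{dist}(y,\mathbb R\theta)<1/2\}$. For $T\notin\mathcal T$ we have $b^2\ge\zeta/4$, so for small $\varepsilon$ the bracket in (12) is at least $e^{c_1b^2/2}-1$. Also $\cosh(\ell a)\ge e^{-\ell b}\cosh(\ell|\theta|)$, and $e^{c_1b^2/4-\ell b}$ is bounded away from zero. Therefore
$$D(T)\ge c\,\varepsilon_T\cosh(\ell|\theta|)\,(e^{c_1\zeta/16}-1)>0\qquad(T\notin\mathcal T). \tag{14}$$

Let $v\perp\theta$ be a unit vector. If $y\in\mathcal T$, then $y\pm v\notin\mathcal T$ and $\langle y\pm v\rangle\asymp\langle y\rangle$. By (13), (14) and convexity of the exponential function,
$$D(y)\ge-C\varepsilon\min_\pm D(y\pm v)\qquad(y\in\mathcal T\setminus\{0\}).$$
The density $f_\tau$ of $T$ satisfies $f_\tau(y+v)+f_\tau(y-v)\ge2e^{-v'\Omega^{-1}v/2}f_\tau(y)$. It follows that
$$\int_{\mathcal T}Df_\tau\ge-C\varepsilon\int_{\mathcal T^c}Df_\tau.$$
If $C\varepsilon<1$, then $E_\tau D(T)>0$ by (14).

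**Part 2.** Take a sequence in $\mathcal V$ with $|\theta|\to\infty$. It suffices to treat two kinds of subsequences.

If $|\tau|\le|\theta|^2$, then $q_{k-1}(\varepsilon_T^2)=O_P(\log|\theta|)$. Acceptance implies $|S|^2\le C+q_{k-1}(\varepsilon_T^2)$, and the probability of this event tends to zero.

If $|\tau|>|\theta|^2$, then $\hat T$ approaches $\{\pm\hat\theta\}$ in probability, so $x\to\infty$ in probability. The critical values for $x$ are bounded, and the power again tends to one. ∎
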